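\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{icor}[ithm]{Corollary}

\newcommand{\sA}{\mathscr{A}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\hb}{\mathrm{H}_{\mathrm{b}}}
\newcommand{\se}{\subseteq}
\newcommand{\inv}{^{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\mathrm{pt}}

\title[Flatmates at infinity and exotic lattices]{Flatmates at infinity and the bounded cohomology\\ of exotic lattices}
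\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every lattice of a thick irreducible Euclidean building of dimension $r\geq 2$, the bounded cohomology with separable dual coefficients vanishes in degrees $0<n<2r$. This includes the exotic buildings, for which no ambient algebraic group exists. The proof combines a relative version of Monod's flatmate theorem with an ergodic theorem for the space of apartments. Ulam stability and the rigidity of actions on the circle follow.
\end{abstract}

\maketitle

\section{Introduction}
The purpose of this article is to prove the following theorem.

\begin{ithm}[Lattices]\label{ithm:main}~\\
Let $\Gamma$ be a lattice of a thick, locally finite, irreducible Euclidean building $X$ of dimension $r\geq 2$.

Then $\hb^n(\Gamma,V)=0$ for all $0<n<2r$ and every separable dual Banach $\Gamma$-module $V$.
\end{ithm}

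\noindent
A \textbf{lattice} of $X$ is a group $\Gamma$ acting on $X$ by automorphisms with finite stabilisers and such that $\sum_e 1/|\Gamma_e|<\infty$, where $e$ ranges over representatives of the orbits of chambers. Any proper cocompact action qualifies. The modules are isometric; they include $\RR$ and all separable unitary representations.

Nothing is assumed about the automorphism group of $X$, which may well be discrete. This matters in dimension two. By Tits's classification, $X$ is a Bruhat--Tits building when $r\geq 3$; see~\cite{Weiss}. For $r=2$ there are also \textbf{exotic} buildings, and many of them admit cocompact lattices~\cite{Kantor,CMSZ,Radu,TW}. In type $\widetilde A_2$, these exotic lattices have no linear representation with infinite image~\cite{BCL}. In type $\widetilde C_2$, some are not residually finite~\cite{TW}. For all such groups, Theorem~\ref{ithm:main} gives
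\[
\hb^2(\Gamma,V)=\hb^3(\Gamma,V)=0 .
\]

\subsection*{Motivations}
For a lattice in a simple algebraic group over a non-Archimedean local field, Theorem~\ref{ithm:main} is known. Degree two is due to Burger and Monod~\cite{BM99,BM02}. Monod~\cite{Mon10} reached twice the rank for coefficients without invariant vectors. He settled the case of trivial coefficients in~\cite{Mon24}, following a strategy that he had proposed with Bucher~\cite{BuM}. All these proofs pass through the ambient algebraic group and use its strong transitivity on the building or the Mautner phenomenon.

Exotic lattices are expected to be as rigid as their algebraic counterparts, but each instance of this principle requires a proof that does without the ambient group. Such proofs have been found for property~(T), in all types by Oppenheim~\cite{Opp}, and in type $\widetilde A_2$ for strong property~(T)~\cite{LSW} and the normal subgroup theorem~\cite{BFL}. For bounded cohomology, we know of no earlier vanishing theorem for an exotic lattice, even in degree two with real coefficients.

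\medskip
A second reason to consider this problem comes from non-positive curvature. A non-elementary group acting properly on a proper CAT(0) space with a rank one isometry has many quasimorphisms~\cite{BF}; Caprace and Fujiwara~\cite{CF} applied this to irreducible buildings that are neither spherical nor Euclidean. For two-dimensional complexes, the rank rigidity theorem of Ballmann and Brin~\cite{BB} leaves only products of trees and Euclidean buildings as alternatives to rank one. Exotic buildings are thus the case that must be understood if bounded cohomology is to detect higher rank, as it does for manifolds~\cite{BF}.

Irreducibility cannot be dropped from Theorem~\ref{ithm:main}, as a product of two free groups shows. We make no claim in degrees $n\geq 2r$.

\subsection*{Stability and rigidity}
Our argument tolerates coefficients on which $\Gamma$ acts only approximately. We thereby obtain Ulam stability, in the sense of~\cite{Kaz,BOT}, with a linear estimate.

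\begin{ithm}[Stability]\label{ithm:ulam}~\\
For $\Gamma$ as in Theorem~\ref{ithm:main}, there is a constant $C$ with the following property. Let $N\in\NN$ and let $\varphi\colon\Gamma\to \mathrm U(N)$ be a map with $\|\varphi(gh)-\varphi(g)\varphi(h)\|\leq\eps$ in operator norm for all $g,h\in\Gamma$.

Then there is a homomorphism $\varphi'\colon\Gamma\to \mathrm U(N)$ with $\|\varphi(g)-\varphi'(g)\|\leq C\eps$ for all $g\in\Gamma$.
\end{ithm}

For lattices in algebraic groups, this is due to Glebsky, Lubotzky, Monod and Rangarajan~\cite{GLMR}, from whom we borrow the framework of asymptotic cohomology. Two further consequences extend results of Burger--Monod~\cite{BM99,BM02} and Ghys~\cite{Ghys} on higher rank lattices.

\begin{icor}[Rigidity]\label{icor:rigid}~\\
Let $\Gamma$ be a cocompact lattice of a building as in Theorem~\ref{ithm:main}.
\begin{enumerate}[(i)]
\item Every quasi-cocycle of $\Gamma$ with values in a unitary representation is bounded. In particular, every quasimorphism is bounded.
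\item Every action of $\Gamma$ on the circle by homeomorphisms has a finite orbit.
\end{enumerate}
\end{icor}

\subsection*{Flatmates at infinity and our approach}
Vertices of a building are \emph{flatmates} if some apartment contains them all. The key result of~\cite{Mon24} is that the complex of flatmates is uniformly acyclic. It rests on \emph{support control}: a subcomplex with few vertices lies in a contractible subcomplex with few vertices. Bounded cohomology can therefore be computed on flatmates. Under a strongly transitive group, an invariant cochain on flatmates comes from a single apartment, where amenability takes over.

A lattice is far from transitive on apartments, and we shall replace transitivity with ergodicity. Ergodicity applies to functions that are invariant under a translation, and translating a cochain requires a direction. We therefore prescribe directions at infinity.

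\begin{ithm}[Relative flatmates]\label{ithm:flat}~\\
Let $\xi,\eta$ be simplices, possibly empty, of the spherical building $\partial X$. Consider the complex whose simplices are the finite sets of vertices of $X$ contained in an apartment $E$ with $\xi,\eta\se\partial E$.

This complex has support control, with a bound depending only on the Weyl group. In particular it is uniformly acyclic.
\end{ithm}

For $\xi=\eta=\varnothing$, we recover Monod's theorem. The second ingredient concerns the space $\sA$ of parametrised apartments $\iota\colon A\to X$, with the natural measure recalled in Section~\ref{sec:apart}. It is a substitute for Moore's ergodicity theorem.

\begin{ithm}[Ergodicity]\label{ithm:erg}~\\
Let $\Gamma$ be a type-preserving lattice of $X$ and let $t\neq 1$ be a translation in the affine Weyl group $W$. Let $V$ be a separable Banach space and let $\rho$ be any map from $\Gamma$ to the linear isometries of $V$. Suppose that $\phi\in L^\infty(\sA,V)$ satisfies
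\[
\|\phi(\gamma\iota)-\rho(\gamma)\phi(\iota)\|\leq\eps
\quad\text{and}\quad
\|\phi(\iota t^n)-\phi(\iota)\|\leq\eps
\]
almost everywhere, for all $\gamma\in\Gamma$ and $n\in\ZZ$.

Then $\phi$ is within $C\eps$ of a constant, where $C$ depends only on $W$.
\end{ithm}

The essential case is that of a singular translation. In type $\widetilde A_2$, the closely related ergodicity of the singular Cartan flow was proved by Bader, Caprace and L\'ecureux~\cite{BCL}; we follow them in using Hopf's argument. Approximate ergodicity statements for semi-simple groups appear in~\cite{GLMR,BCFS}.

Together, Theorems~\ref{ithm:flat} and~\ref{ithm:erg} show that bounded cohomology vanishes in all positive degrees once directions at infinity are added to the coefficients. To remove these directions, we apply the Solomon--Tits theorem twice, as Monod did for algebraic groups in~\cite{Mon10}. This last step is responsible for the bound $2r$.

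\section{Measure-theoretic methods}
\subsection{Notation}
From now on $X$ is as in Theorem~\ref{ithm:main}, with its complete system of apartments. Our reference for buildings is~\cite[Ch.~4, 5, 11]{AB}.

The model apartment $A$ is a triangulated copy of $\RR^r$ on which $W$ acts. We write $T<W$ for the group of translations and $W_0=W/T$. Fix a special vertex $o$ and two opposite sectors $Q^\pm$ based at $o$. Let $d^\pm$ be the chamber of $Q^\pm$ containing $o$ and let $c^\pm$ be its chamber at infinity. Sectors and half-apartments will often be viewed as sets of chambers. A translation $t\in T$ is \textbf{dominant} if $tQ^+\se Q^+$ and \textbf{regular} if it is parallel to no wall. A wall \textbf{cuts} a set of chambers if it separates two of them.

Let $\sA$ be the set of type-preserving isomorphisms $\iota$ from $A$ onto apartments of $X$. It is locally compact and second countable for pointwise convergence. Type-preserving automorphisms of $X$ act on the left and $W$ acts on the right. The types of simplices at infinity are indexed by the subsets of $\{1,\ldots,r\}$, in such a way that every $\iota$ induces a type-preserving map $\partial A\to\partial X$.

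The following standard facts will be used repeatedly.
\begin{enumerate}[(B1)]
\item Two apartments meet in an intersection of half-apartments, and some type-preserving isomorphism between them fixes the intersection pointwise. The same holds in $\partial X$, whose apartments are the boundaries of the apartments of $X$.
\item Every map from a set of chambers of $A$ to chambers of $X$ which preserves the Weyl distance extends to an element of $\sA$.
\item For every wall $m$ of $A$ there is $q_m\geq 2$ such that, for all $\iota\in\sA$ and all panels $p\se m$, the panel $\iota p$ lies in exactly $q_m+1$ chambers. Moreover $q_{wm}=q_m$ for $w\in W$.
\end{enumerate}
For (B3) one uses that all residues of rank two are thick and spherical; see~\cite{Par}.

\subsection{The space of apartments}\label{sec:apart}
Given a finite set $B\neq\varnothing$ of chambers of $A$, a \textbf{cylinder} over $B$ is a set of the form $\{\iota\in\sA:\iota|_B=\iota_0|_B\}$ with $\iota_0\in\sA$. Cylinders are compact and open. Define
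\[
\lambda(B)=\prod_{m\text{ cuts }B} q_m\inv .
\]
The next two lemmas are in the spirit of the constructions in~\cite{BCL,BFL}.

\begin{lem}\label{lem:mu}
There is a unique Borel measure $\mu$ on $\sA$ giving mass $\lambda(B)$ to every cylinder over every $B$.
\end{lem}

\begin{proof}
Two elements of $\sA$ that agree on $B$ agree on its convex hull, and this hull is cut by the same walls as $B$. We may thus restrict to convex sets.

Let $B$ be convex and let $b\notin B$ be adjacent to $b'\in B$ across a wall $m$. Then $m$ does not cut $B$, and it is the only additional wall cutting $B\cup\{b\}$. Given $\iota_0$, we can send $b$ to any of the $q_m$ chambers other than $\iota_0b'$ on the relevant panel, and this extension of $\iota_0|_B$ preserves the Weyl distance. By (B2), each cylinder over $B$ is therefore a disjoint union of $q_m$ cylinders over the hull of $B\cup\{b\}$. Every inclusion of finite convex sets is a succession of such steps. Hence the prescribed masses are consistent, and Kolmogorov's theorem applies.
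\end{proof}

The measure $\mu$ has full support. It is invariant under $W$ and under all type-preserving automorphisms. For any set $B\neq\varnothing$ of chambers, finite or not, we denote by $\EE_B$ the conditional expectation with respect to $\iota|_B$. This makes sense because the cylinders over a single chamber have mass one.

\begin{lem}\label{lem:markov}
Let $B_1,B_2$ be sets of chambers with $B_0=B_1\cap B_2\neq\varnothing$. Suppose that every wall cutting both $B_1$ and $B_2$ also cuts $B_0$.

Then $\iota|_{B_1}$ and $\iota|_{B_2}$ are independent conditionally on $\iota|_{B_0}$. In particular $\EE_{B_1}\EE_{B_2}=\EE_{B_0}$.
\end{lem}

\begin{proof}
If the sets are finite, the assumption gives $\lambda(B_1\cup B_2)\lambda(B_0)=\lambda(B_1)\lambda(B_2)$. Thus the conditional probability of every pair of restrictions that occurs is the product of its marginals. Since the total mass is one, all pairs occur, and independence follows.

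In general, fix finite sets $B_i'\se B_i$ for $i=1,2$. The assumption holds for $B_1'\cup B_0'$ and $B_2'\cup B_0'$ as soon as the finite set $B_0'\se B_0$ is large enough. Let $B_0'$ exhaust $B_0$ and use martingale convergence.
\end{proof}

Now let $\Gamma$ be a type-preserving lattice. Define $\chi(\iota)=1/|\Gamma_e|$ if $e=\iota d^+$ is one of the chosen orbit representatives, and $\chi(\iota)=0$ otherwise. Then $\chi$ is integrable and $\sum_\gamma\chi(\gamma\iota)=1$. For a $\Gamma$-invariant function $u\geq 0$, unfolding shows that $\int u\chi\,d\mu$ is the same for all non-negative functions $\chi$ satisfying this identity, in particular for the $W$-translates of $\chi$. We have thus obtained a \emph{finite $W$-invariant measure} on the $\Gamma$-invariant Borel subsets of $\sA$. It has the same null sets as $\mu$.

\subsection{Ergodicity}
\begin{proof}[Proof of Theorem~\ref{ithm:erg}]
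Write $\phi^w(\iota)=\phi(\iota w)$ for $w\in W$. Norms of functions are essential suprema unless a point is specified.

\smallskip
\emph{Step 1. Let $H$ be a set of chambers such that the sets $t^{-n}H$ increase and exhaust $A$. Then $\|\phi-\EE_H\phi\|\leq 4\eps$.}

Put $u_n(\iota)=\|(\phi-\EE_{t^{-n}H}\phi)(\iota)\|$ and $v_n(\iota)=\inf_\gamma u_n(\gamma\iota)$. By martingale convergence, $u_n$ and hence $v_n$ tend to zero almost everywhere. Conditional expectations commute with $\gamma$ and with $\rho(\gamma)$, so the first assumption gives $u_n\leq v_n+2\eps$. Since $\EE_H(\phi^{t^n})=(\EE_{t^{-n}H}\phi)^{t^n}$, the second assumption gives
\[
u_0(\iota)\leq u_n(\iota t^n)+2\eps\leq v_n(\iota t^n)+4\eps .
\]
The functions $v_n$ are $\Gamma$-invariant and $t$ preserves the finite measure constructed above. Therefore $v_n(\iota t^n)$ tends to zero in measure, and $u_0\leq4\eps$.

\smallskip
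\emph{Step 2. If $s$ is the reflection in a wall $m$ not parallel to $t$, then $\|\phi^s-\phi\|\leq48\eps$.}

Let $H$ and $sH$ be the half-apartments bounded by $m$. Step~1 applies to one of them for $t$ and to the other for $t\inv$. Let $S$ be the set of chambers of $H$ having a panel in $m$. A wall that cuts both $H$ and $sH\cup S$ is not parallel to $m$, and hence cuts $S$. By Lemma~\ref{lem:markov}, the function $\psi=\EE_H\EE_{sH}\phi$ depends only on $\iota|_S$. Likewise $\psi'=\EE_{sH}\EE_H\phi$ depends only on $\iota|_{sS}$. Both are within $8\eps$ of $\phi$.

Fix $b\in S$ and let $p$ be its panel in $m$. The chambers in $\iota S$ are the projections of $\iota b$ to the panels of $\iota m$. Thus we can write
\[
\psi=\psi(\iota|_m,\iota b),\qquad \psi'=\psi'(\iota|_m,\iota sb).
\]
Conditionally on $\iota|_m$, the pair $(\iota b,\iota sb)$ is uniformly distributed among the ordered pairs of distinct chambers containing $\iota p$. Indeed, all such pairs occur, since by (B2) either entry can be changed while keeping $\iota$ fixed on the other half-apartment. They are equally likely because, for every finite $S'\se S$ containing $b$, all cylinders over $S'\cup sS'$ have the same mass.

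Consequently, for almost every $\iota|_m$ and all distinct chambers $e,e'$ containing $\iota p$, we have $\|\psi(\iota|_m,e)-\psi'(\iota|_m,e')\|\leq16\eps$. Thickness provides a third chamber, whence $\|\psi(\iota|_m,e)-\psi(\iota|_m,e')\|\leq32\eps$. As $s$ fixes $m$ pointwise, this means $\|\psi^s-\psi\|\leq32\eps$, and the claim follows.

\smallskip
\emph{Step 3. There is $C_1$, depending only on $W$, with $\|\phi^w-\phi\|\leq C_1\eps$ for all $w\in W$.}

Consider the span of the normals to the walls that are not parallel to $t$. It is preserved by the linear reflections along these normals. It is also preserved by the other reflections of $W_0$, since they fix $t$. By irreducibility it is all of $\RR^r$. Composing reflections in parallel walls, we find a regular translation all of whose powers are products of at most $2r$ reflections as in Step~2. The assumptions of the theorem hold for this translation with $96r\eps$ in place of $\eps$. Applying Step~2 to it, we control all reflections of $W$.

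It remains to note that every $w\in W$ is a product of boundedly many reflections. Indeed $W_0$ is finite, $T$ is generated by the products of two reflections in parallel walls, and there are finitely many directions of walls.

\smallskip
\emph{Step 4. Conclusion.}
By Step~3, we can apply Step~1 to a regular dominant translation and to its inverse. Thus $\phi$ is within $C_2\eps$ of $\EE_{Q^+}\EE_{Q^-}\phi$, with $C_2$ depending only on $W$. No wall cuts both $Q^+$ and $Q^-\cup\{d^+\}$, so by Lemma~\ref{lem:markov} this function has the form $F(\iota d^+)$. Step~3 now gives
\[
\|F(\iota wd^+)-F(\iota d^+)\|\leq (C_1+2C_2)\eps
\]
for all $w$ and almost all $\iota$. This holds in fact for all $\iota$, because cylinders have positive measure. Any two chambers of $X$ lie in a common apartment, so $F$ is within $(C_1+2C_2)\eps$ of a constant.
\end{proof}

\subsection{Measures at infinity}
Let $\Delta_I$ be the compact space of simplices of type $I$ in $\partial X$. Thus $\Delta_\varnothing$ is a point, and we write $\Delta$ for the space of chambers. Let $c^\pm_I$ be the face of type $I$ of $c^\pm$. Given two types $I,J$, consider the continuous map
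\[
\pi=\pi_{I,J}\colon\sA\longrightarrow\Omega_{I,J}=\Delta_I\times\Delta_J,\qquad \pi(\iota)=(\iota c^+_I,\iota c^-_J).
\]
Any measure class $\nu$ on $\Delta$ projects to classes $\nu_I$ on $\Delta_I$, and we equip $\Omega_{I,J}$ with $\nu_I\otimes\nu_J$. The class in the next statement is the harmonic one, studied for instance in~\cite{RT}. We include the proof since we need its precise relation to $\mu$.

\begin{prop}\label{prop:boundary}
There is a measure class $\nu$ on $\Delta$, invariant under type-preserving automorphisms, such that for all $I,J$:
\begin{enumerate}[(i)]
\item if $O\se\sA$ is open and $N\se\Omega_{I,J}$ is Borel, then $O\cap\pi\inv(N)$ is null if and only if $\pi(O)\cap N$ is null;
\item the $\sigma$-compact set $\pi(\sA)$ is conull.
\end{enumerate}
\end{prop}

\begin{proof}
For a chamber $e$ of $X$, let $\nu_e$ be the law of $\iota c^+$ on the cylinder $\{\iota d^+=e\}$. Its support $\Delta(e)$ consists of those $c\in\Delta$ for which the sector towards $c$, based at the vertex of $e$ of the type of $o$, contains $e$. Given $e$, the data of $\iota c^+$ and of $\iota|_{Q^+}$ are equivalent.

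If $t$ is dominant and $\iota d^+=e$, call $\iota td^+$ a \emph{$t$-descendant} of $e$. No wall cuts both $\{d^+,td^+\}$ and $tQ^+$. By Lemma~\ref{lem:markov}, the set $\Delta(e)$ is the disjoint union of the $\Delta(e')$ over the $t$-descendants $e'$, and $\nu_e$ is the average of the corresponding $\nu_{e'}$. Two sectors with the same chamber at infinity share a subsector. Hence $\Delta(e_1)\cap\Delta(e_2)$ is a union of sets $\Delta(e')$ with $e'$ a descendant of both $e_1$ and $e_2$. It follows that there is a unique class $\nu$ whose restriction to each $\Delta(e)$ is that of $\nu_e$.

\smallskip
Let $\Delta_I(e)$ be the projection of $\Delta(e)$ to $\Delta_I$. We claim that the projection of $\nu_e$ is equivalent to the restriction of $\nu_I$ to $\Delta_I(e)$. We may assume $I\neq\varnothing$. Let $x$ be the vertex of $e$ of the type of $o$ and let $D$ be the number of chambers containing a vertex of this type. The sum $\nu_x$ of the $\nu_{e_1}$ over all chambers $e_1\ni x$ represents $\nu$. Choose $t\in T$ pointing to the interior of $c^+_I$. When $\iota o=x$, the vertices $\iota t^no$ for $n\geq 0$ depend only on $\iota c_I^+$, and together they determine it. They thus define a generating sequence of nested finite partitions of $\Delta_I$. Put $\lambda_n=\lambda(\{d^+,t^nd^+\})$. An atom of the $n$-th partition has mass at most $D^2\lambda_n$ for the projection of $\nu_x$. If it meets $\Delta_I(e)$, it has mass at least $\lambda_n$ for the projection of $\nu_e$. By martingale convergence, the density of the latter measure with respect to the former is at least $D^{-2}$ on $\Delta_I(e)$. This proves the claim.

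\smallskip
Consider now a cylinder $O=\{\iota td^+=e,\ \iota t\inv d^-=e'\}$ with $t$ dominant. No wall cuts two of the three sets $tQ^+$, $\{td^+,t\inv d^-\}$ and $t\inv Q^-$. By Lemma~\ref{lem:markov} and $W$-invariance, the law of $(\iota c^+,\iota c^-)$ on $O$ is $\nu_e\otimes\nu_{e'}$. By compactness,
\begin{equation}\label{eq:product}
\{(\iota c^+,\iota c^-):\iota\in O\}=\Delta(e)\times\Delta(e').
\end{equation}
Together with the claim, this proves (i) for such cylinders. Every open set is a countable union of them, so (i) holds in general.

\smallskip
For (ii), it suffices to show that almost every chamber is opposite to a given $c'\in\Delta$. Fix a regular dominant $t$. Given any $e$, choose $\iota$ with $\iota d^+=e$ and put $y=\iota to$. Let $e'\ni y$ be the chamber with $c'\in\Delta(e')$. The link of $y$ is a thick spherical building, so some chamber $e''\ni y$ is opposite there to both $e'$ and $\iota td^-$. A minimal gallery from $d^+$ to $td^+$ passes through $td^-$; hence $e''$ is a $t$-descendant of $e$ by (B2). By~\eqref{eq:product} for the trivial translation, all of $\Delta(e'')$ is opposite to $c'$. Thus the chambers opposite to $c'$ have $\nu_e$-measure at least $\lambda(\{d^+,td^+\})$, for every $e$. The $t^n$-descendants generate the Borel sets of $\Delta(e)$, and L\'evy's zero--one law concludes the proof.
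\end{proof}

\subsection{A measurable Solomon--Tits theorem}
Let $V$ be a separable Banach space and $S$ a standard measure space of parameters. Define
\[
P^p=\bigoplus_{|I|+|J|=p}L^\infty(\Omega_{I,J}\times S,V),\qquad 0\leq p\leq 2r .
\]
Orienting simplices by the order of types, we view $P^\bullet$ as the augmented complex of measurable cochains on the join $\partial X*\partial X$. We denote its differential by $D$. The following lemma adapts to our setting a step of~\cite{Mon10}.

\begin{lem}\label{lem:ST}
There are operators $K\colon P^{p+1}\to P^p$, with norms bounded in terms of $W$ only, such that $DK+KD$ is the identity in all degrees $p<2r$.
\end{lem}

\begin{proof}
Consider first the complex $\bigoplus_I L^\infty(\Delta_I\times S,V)$ of a single copy of $\partial X$, with differential $D_1$. We omit the parameters from the notation.

For $|I|<r$, let $C_I$ be the intersection of the half-apartments of $\partial A$ containing $c^-$ and $c^+_I$. It contains $c^-$ but not $c^+$. It is therefore star-shaped about the barycentre of $c^-$, and hence contractible. We can thus choose inductively integral $|I|$-chains $z_I$ in $C_I$ such that $z_\varnothing$ is a vertex of $c^-$ and
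\[
\partial z_I=c_I^+-\sum_{i\in I}\pm z_{I\setminus\{i\}},\qquad\text{where}\quad \partial c^+_I=\sum_{i\in I}\pm c^+_{I\setminus\{i\}} .
\]
Let $f$ be a cochain on the simplices with $|I|+1$ vertices. Every simplex of $\partial A$ is a $W$-translate of a face of $c^+$, and $\mu$ is $W$-invariant. Hence the class of the function $\iota\mapsto f(\iota z_I)$ depends only on the class of $f$. By (B1), this function factors through $(\iota c_I^+,\iota c^-)$. Proposition~\ref{prop:boundary} identifies it with an element of $L^\infty(\Delta_I\times\Delta,V)$. Integrate the second variable against a fixed probability measure in the class $\nu$, and call the result $hf$.

The relation defining $z_I$ shows that the chain map $R=1-D_1h-hD_1$ vanishes in degrees $|I|<r$. These operators can be applied to either variable of $\Omega_{I,J}$, the other being a parameter. With the usual sign rule, $K=h\otimes1+R\otimes h$ satisfies $DK+KD=1-R\otimes R$. The last term vanishes in degrees $p<2r$.
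\end{proof}

\section{The flatmate complex relative to infinity}
\subsection{Apartments through two simplices}
Given a pair $\omega=(\xi,\eta)$ of simplices of $\partial X$, let $\sE_\omega$ be the set of apartments $E$ of $X$ with $\xi,\eta\se\partial E$. It is not empty. The next statement plays the role of~\cite[Prop.~3.1]{Mon24}, with a chamber at infinity as the centre.

\begin{prop}\label{prop:cover}
There is a chamber $c_0$ of $\partial X$ such that every $E\in\sE_\omega$ is covered by at most $|W_0|$ apartments $E''\in\sE_\omega$ with $c_0\se\partial E''$.
\end{prop}

\begin{proof}
Pick $E_0\in\sE_\omega$ and let $M$ be the intersection of the half-apartments of $\partial E_0$ containing $\xi$ and $\eta$. Let $\kappa$ be a simplex of maximal dimension in $M$, possibly empty, and let $c_0$ be any chamber containing $\kappa$. By convexity of $M$, every wall of $\partial E_0$ containing $\kappa$ contains $M$.

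Let $E\in\sE_\omega$. By (B1) we have $M\se\partial E$, and every wall of $\partial E$ containing $\kappa$ contains $M$. Let $\kappa'$ be the simplex opposite to $\kappa$ in $\partial E$. A half-apartment of $\partial E$ containing $\kappa$ and $\kappa'$ contains them in its wall. By (B1) again, \emph{every apartment whose boundary contains $\kappa$ and $\kappa'$ belongs to $\sE_\omega$.}

Let $x$ be an interior point of a chamber $e$ of $E$. Choose an apartment $E'\supseteq e$ with $c_0\se\partial E'$, and an isomorphism $E'\to E$ as in (B1). It fixes the rays from $x$ to $\kappa$, which lie in both apartments. It therefore maps $c_0$ to a chamber $c_1\supseteq\kappa$ of $\partial E$. Let $c\supseteq\kappa'$ be the chamber opposite to $c_1$ in $\partial E$.

The rays from $x$ to the barycentres of $c_0$ and of $c_1$ coincide inside $e$. Hence the rays from $x$ to the barycentres of $c_0$ and of $c$ form a geodesic line. This line lies in an apartment $E''$, and $c_0,c$ are opposite chambers of $\partial E''$. In particular, $E''$ belongs to $\sE_\omega$ and is determined by $c$. There are at most $|W_0|$ possibilities for $c$. The corresponding apartments cover a dense subset of $E$, and hence all of $E$.
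\end{proof}

\subsection{The flatmate complex}
Let $F_\omega$ be the complex of Theorem~\ref{ithm:flat}. Its simplices are the finite non-empty sets of vertices contained in some member of $\sE_\omega$. The precise form of support control is as follows.

\begin{thm}\label{thm:control}
There is a function $\varphi\colon\NN\to\NN$, depending only on $W$, such that every subcomplex of $F_\omega$ with $n\geq1$ vertices lies in a contractible subcomplex with at most $\varphi(n)$ vertices.
\end{thm}

\begin{proof}
Choose a member of $\sE_\omega$ containing each of the fewer than $2^n$ simplices of the given subcomplex. Cover each of these apartments as in Proposition~\ref{prop:cover}. Let $\sE'$ be the family of covering apartments, and let $\sE$ consist of $\sE'$ and the original apartments. Then $\sE$ has at most $N=(|W_0|+1)2^n$ members, and it has the same union as $\sE'$.

Non-empty intersections of apartments are convex subcomplexes. By the nerve lemma~\cite[Lem.~1.1]{Bj}, the nerves of $\sE$ and of $\sE'$ are both homotopy equivalent to this union. The members of $\sE'$ share a sector pointing to $c_0$, so their nerve is a simplex. Thus the nerve of $\sE$ is contractible.

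Form a set $Y$ by adding to the $n$ given vertices one vertex from each non-empty intersection of members of $\sE$. Consider the union of the full simplices on the sets $Y\cap E$, for $E\in\sE$. This is a subcomplex of $F_\omega$ with at most $n+2^N$ vertices, and it contains the given one. Its cover by these simplices has the same nerve as $\sE$. It is therefore contractible.
\end{proof}

Let $C_\bullet(F_\omega)$ be the augmented real chain complex spanned by the ordered tuples of vertices, repetitions allowed, that lie in a simplex of $F_\omega$. We endow it with the $\ell^1$-norm.

From now on we take $\omega\in\pi(\sA)\se\Omega_{I,J}$. Then
\begin{equation}\label{eq:fibre}
\sE_\omega=\{\iota A:\pi(\iota)=\omega\}.
\end{equation}
Indeed, by (B1) at infinity, any parametrisation of $E\in\sE_\omega$ can be moved into $\pi\inv(\omega)$ by an element of $W$. In particular, the set of those $\omega$ for which a given tuple belongs to $C_\bullet(F_\omega)$ is $\sigma$-compact.

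We now apply Monod's support control principle~\cite[Thm.~2.1]{Mon24}. We repeat the argument in order to keep track of the dependence on $\omega$.

\begin{cor}\label{cor:homotopy}
There are contracting homotopies $h_\omega$ of $C_\bullet(F_\omega)$ whose norms in each degree are bounded independently of $\omega$, and such that $h_\omega(y)$ is a Borel function of $\omega$ for every tuple $y$.
\end{cor}

\begin{proof}
Enumerate the integral chains on the countable vertex set of $X$. In degree $-1$, let $h_\omega(1)$ be the first vertex of $F_\omega$. Suppose that $h_\omega$ is defined, integral and uniformly bounded below degree $q$, and let $y$ be a $(q+1)$-tuple. Then $z=y-h_\omega\partial y$ is an integral cycle of bounded norm, and so it involves a bounded number of vertices. By Theorem~\ref{thm:control}, it lies in a contractible subcomplex with a bounded number of vertices. Up to isomorphism, there are only finitely many such pairs of a complex and a cycle. Hence $z$ has an integral filling of norm at most some constant depending only on $q$ and $W$. Define $h_\omega(y)$ to be the first such filling. This choice is Borel.
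\end{proof}

The norm estimate applies to any pair $(\xi,\eta)$, so Theorem~\ref{ithm:flat} is proved as well.

\section{Vanishing theorems}
\subsection{Asymptotic modules}
We prove Theorems~\ref{ithm:main} and~\ref{ithm:ulam} together, using a variant of the formalism of~\cite{GLMR}.

An \textbf{asymptotic module} for $\Gamma$ is a sequence $(V_k,\rho_k)_{k\in\NN}$ of the following kind. Each $V_k$ is a separable dual Banach space, each $\rho_k$ maps $\Gamma$ to weak-$*$ continuous linear isometries of $V_k$ onto itself, and
\[
\sup_{\gamma,\gamma'}\|\rho_k(\gamma\gamma')-\rho_k(\gamma)\rho_k(\gamma')\|\longrightarrow0 .
\]
Fix such a sequence. For a standard measure space $S$, let $\sL(S)$ be the space of bounded sequences $f_k\in L^\infty(S,V_k)$, modulo those that tend to zero in norm. If $\Gamma$ acts on $S$ preserving the measure class, let $\sL(S)^\Gamma$ be the subspace defined by
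\[
\sup_{\gamma}\|f_k\circ\gamma-\rho_k(\gamma)f_k\|\longrightarrow0 .
\]
We record two elementary facts.
\begin{enumerate}[(L1)]
\item Uniformly bounded linear operators on the spaces $L^\infty(S,V_k)$ induce operators on $\sL(S)$. If they commute with precomposition by $\Gamma$ and with all $\rho_k(\gamma)$, they preserve the subspace $\sL(S)^\Gamma$. The same applies to operators between two spaces $S,S'$.
\item If $Z$ is a countable free $\Gamma$-set with a set $Z_0$ of orbit representatives, then restriction identifies $\sL(S\times Z)^\Gamma$ with $\sL(S\times Z_0)$. The inverse is given by $f_k(\gamma s,\gamma z)=\rho_k(\gamma)f_k(s,z)$ for $z\in Z_0$.
\end{enumerate}
Recall also that $L^\infty(S,V_k)$ is the dual of the $L^1$-space with values in the predual of $V_k$.

\begin{thm}\label{thm:asymptotic}
Let $\Gamma$ be a lattice of $X$ and $Z\neq\varnothing$ a countable free $\Gamma$-set. For every asymptotic module, the complex $\sL(Z^{\bullet+1})^\Gamma$ with the homogeneous coboundary $\delta$ is exact in degrees $0<n<2r$.
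\end{thm}

A primitive for a finite index subgroup can be averaged over the cosets. For the proof we may therefore assume that $\Gamma$ is type-preserving.

\subsection{Coefficients at infinity}
\begin{prop}\label{prop:column}
Suppose that $I$ and $J$ are not both empty and put $\Omega=\Omega_{I,J}$. Then the complex $\sL(\Omega\times Z^{\bullet+1})^\Gamma$ is exact in all positive degrees. Its cocycles of degree zero are the constants $\sL(\pt)^\Gamma$.
\end{prop}

\begin{proof}
We replace $\Omega$ with its conull invariant subset $\pi(\sA)$. A cocycle of degree zero is an element of $\sL(\Omega)^\Gamma$. Its pull-back to $\sA$ is $T$-invariant, so it is constant by Theorem~\ref{ithm:erg} and Proposition~\ref{prop:boundary}. We turn to positive degrees.

\smallskip
\emph{Step 1: passing to flatmates.}
Let $\sF^n$ be the set of pairs $(\omega,y)$, where $y$ is an $(n+1)$-tuple in $C_n(F_\omega)$. This is a Borel subset of the product of $\Omega$ with a countable set, and we give it the induced measure class. We claim that it suffices to prove the exactness of $\sL(\sF^\bullet)^\Gamma$ in positive degrees.

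Let $C_\bullet(Z)$ be the augmented chain complex of all tuples in $Z$. Define chain maps $u_\omega\colon C_\bullet(Z)\to C_\bullet(F_\omega)$ by induction, starting with the identity in degree $-1$: for a tuple $z$ in a fixed set of orbit representatives, put
\[
u_\omega(z)=h_\omega u_\omega(\partial z),\qquad u_\omega(\gamma z)=\gamma\, u_{\gamma\inv\omega}(z).
\]
By Corollary~\ref{cor:homotopy}, this family is Borel, equivariant and uniformly bounded in each degree. Since stabilisers are finite, there is an equivariant map from the vertices of $X$ to finitely supported probability measures on $Z$. It extends multilinearly to a chain map $v\colon C_\bullet(F_\omega)\to C_\bullet(Z)$ of norm one. The same induction, with the cone on a point of $Z$ in place of $h_\omega$, gives a Borel, equivariant and uniformly bounded family of homotopies between $vu_\omega$ and the identity. By (L1), the identity of $\sL(\Omega\times Z^{\bullet+1})^\Gamma$ factors up to homotopy through $\sL(\sF^\bullet)^\Gamma$. This proves the claim.

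\smallskip
\emph{Step 2: translating towards infinity.}
Choose $t\in T$, $t\neq1$, pointing to a vertex of $c_I^+$ or of $c_J^-$. Define a self-map $\theta_\omega$ of the vertex set of $F_\omega$ by
\[
\theta_\omega(\iota a)=\iota(ta)\qquad\text{whenever }\pi(\iota)=\omega .
\]
This is well defined, since it moves each vertex by a fixed distance along the ray to a point at infinity determined by $\omega$. The family $\theta_\omega$ is Borel and equivariant, and $\theta_\omega$ preserves every apartment in $\sE_\omega$. The prism operator
\[
(y_0,\ldots,y_n)\longmapsto\sum_{i=0}^n(-1)^i(y_0,\ldots,y_i,\theta_\omega^jy_i,\ldots,\theta_\omega^jy_n)
\]
therefore takes values in $C_{n+1}(F_\omega)$. It is a homotopy between $\theta_\omega^j$ and the identity, of norm at most $n+1$ for every $j$.

Average the dual operators over $0\leq j<N$ and take a weak-$*$ limit along a non-principal ultrafilter in $N$. The coboundary, the action of $\Gamma$ and the maps $\rho_k(\gamma)$ are weak-$*$ continuous, so (L1) applies to the limits. We conclude that every cocycle in $\sL(\sF^n)^\Gamma$ is cohomologous to a cocycle $f=(f_k)$ such that $f_k(\omega,\theta_\omega y)=f_k(\omega,y)$ for all $k$.

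\smallskip
\emph{Step 3: reduction to one apartment.}
For an $(n+1)$-tuple $a$ of vertices of $A$, define $\widehat f_k(a)\in L^\infty(\sA,V_k)$ by
\[
\widehat f_k(a)(\iota)=f_k(\pi(\iota),\iota a).
\]
Apply Proposition~\ref{prop:boundary}(i) to the countably many open sets $\{\iota:\iota a=y\}$. In view of~\eqref{eq:fibre}, it shows that $\widehat f_k(a)$ is well defined and that
\begin{equation}\label{eq:isometry}
\|f_k\|=\sup_a\|\widehat f_k(a)\| .
\end{equation}
This identity holds for any cochain, and $f\mapsto\widehat f$ commutes with $\delta$.

By Step~2, the function $\widehat f_k(a)$ is $t$-invariant. It is also equivariant up to an error which tends to zero with $k$, uniformly in $a$ and $\gamma$. Theorem~\ref{ithm:erg} provides vectors $\kappa_k(a)\in V_k$ with
\[
\sup_a\|\widehat f_k(a)-\kappa_k(a)\|\longrightarrow0 .
\]
Let $W'<W$ be the subgroup fixing $c_I^+$ and $c_J^-$. For $w\in W'$ we have $\widehat f_k(wa)(\iota)=\widehat f_k(a)(\iota w)$. Thus, up to errors tending to zero uniformly, $\kappa_k$ is a $W'$-invariant cocycle on the vertex set of $A$, and its values are fixed by all $\rho_k(\gamma)$.

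The group $W'$ is virtually abelian; let $\mathfrak m$ be a two-sided invariant mean on it. After averaging with $\mathfrak m$ in the weak-$*$ sense, we can assume that $\kappa_k$ is exactly $W'$-invariant. Define
\[
\beta_k(a_1,\ldots,a_n)=\mathfrak m\big(w\mapsto\kappa_k(wo,a_1,\ldots,a_n)\big).
\]
Then $\beta_k$ is bounded and $W'$-invariant, its values are asymptotically fixed, and $\|\delta\beta_k-\kappa_k\|\to0$.

Finally, put $b_k(\omega,\iota a)=\beta_k(a)$ whenever $\pi(\iota)=\omega$. To see that this is well defined, suppose that $\iota a=\iota'a'$ with $\pi(\iota)=\pi(\iota')=\omega$. The intersection of $\iota A$ and $\iota'A$ contains this tuple, as well as the rays from its vertices to both simplices of $\omega$. An isomorphism as in (B1) thus yields $w\in W'$ with $wa=a'$, whence $\beta_k(a)=\beta_k(a')$. The function $b_k$ is Borel and $\Gamma$-invariant, with asymptotically fixed values. Hence $b=(b_k)$ lies in $\sL(\sF^{n-1})^\Gamma$, and~\eqref{eq:isometry} gives $\delta b=f$.
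\end{proof}

\subsection{Lattices}
\begin{proof}[Proof of Theorem~\ref{thm:asymptotic}]
Consider the first quadrant double complex
\[
M^{p,q}=\bigoplus_{|I|+|J|=p}\sL(\Omega_{I,J}\times Z^{q+1})^\Gamma
\]
with the differentials $D$ and $\delta$. By (L2) and Lemma~\ref{lem:ST}, it is $D$-exact for $p<2r$. Therefore its total cohomology vanishes in degrees less than $2r$.

Now take the $\delta$-cohomology first. The column $p=0$ gives the groups to be computed. By Proposition~\ref{prop:column}, the other columns contribute only for $q=0$. The resulting row $q=0$ is the augmented cochain complex of a simplex with $2r$ vertices, with coefficients in $\sL(\pt)^\Gamma$; it is exact. The second page of the spectral sequence is thus concentrated in $p=0$, $q>0$. Hence the cohomology of the column $p=0$ in positive degrees is the total cohomology, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm:main}]
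Take $Z=\Gamma$ and the constant sequence $V_k=V$. Let $f$ be a bounded equivariant cocycle of degree $0<n<2r$. Theorem~\ref{thm:asymptotic} gives a bounded sequence of cochains $b_k$ which are equivariant up to errors tending to zero and satisfy $\|\delta b_k-f\|\to0$. Any weak-$*$ cluster point of this sequence is a bounded equivariant primitive of $f$.
\end{proof}

\subsection{Stability and rigidity}
The deduction of stability follows the scheme of~\cite{Kaz,GLMR}. Call $\sup_{g,h}\|\varphi(gh)-\varphi(g)\varphi(h)\|$ the \textbf{defect} of a map $\varphi\colon\Gamma\to\mathrm U(N)$.

\begin{proof}[Proof of Theorem~\ref{ithm:ulam}]
We claim that there are $\eps_0,C_0>0$, independent of $N$, such that every map of defect $\eps\leq\eps_0$ is within $C_0\eps$ of a map of defect at most $\eps/2$. By iteration, such a map is then within $2C_0\eps$ of a homomorphism. For $\eps>\eps_0$ the trivial homomorphism is within $2\eps/\eps_0$. The claim thus implies the theorem.

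Suppose that it fails. Then there are maps $\varphi_k\colon\Gamma\to\mathrm U(N_k)$ of defect $0<\eps_k\leq1/k$ such that no map within $k\eps_k$ of $\varphi_k$ has defect at most $\eps_k/2$. Let $V_k$ be the space of skew-Hermitian $N_k\times N_k$ matrices with the operator norm, and let $\rho_k(g)$ be conjugation by $\varphi_k(g)$. This is an asymptotic module. For large $k$ we can write
\[
\varphi_k(g)\varphi_k(h)=\exp\big(\eps_k c_k(g,h)\big)\varphi_k(gh)
\]
with $c_k(g,h)\in V_k$ of norm at most $2$. Associativity gives
\[
c_k(g,h)+c_k(gh,l)=\rho_k(g)c_k(h,l)+c_k(g,hl)+O(\eps_k).
\]
Thus the functions $\rho_k(g_0)c_k(g_0\inv g_1,g_1\inv g_2)$ define a cocycle in $\sL(\Gamma^3)^\Gamma$. Since $2<2r$, Theorem~\ref{thm:asymptotic} provides uniformly bounded maps $b_k\colon\Gamma\to V_k$ with
\[
c_k(g,h)=\rho_k(g)b_k(h)-b_k(gh)+b_k(g)+o(1),
\]
uniformly in $g,h$. The map $g\mapsto\exp(-\eps_kb_k(g))\varphi_k(g)$ is within $O(\eps_k)$ of $\varphi_k$. Expanding to first order shows that its defect is $o(\eps_k)$, a contradiction.
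\end{proof}

\begin{proof}[Proof of Corollary~\ref{icor:rigid}]
A group acting properly and cocompactly on $X$ has property~(T)~\cite{Opp}.

For (i), let $f$ be a quasi-cocycle, that is, a map whose coboundary is bounded. Since $\Gamma$ is countable, we can assume that the representation is separable. By Theorem~\ref{ithm:main} in degree two, $f$ is the sum of a bounded map and a cocycle. The cocycle is bounded by property~(T).

For (ii), we can pass to a subgroup of index at most two and assume that the action preserves the orientation. Its real bounded Euler class vanishes by Theorem~\ref{ithm:main}. Hence the action is semi-conjugate to an action by rotations~\cite[Ch.~10]{Fri}. This group of rotations is finite by property~(T), and so the original action has a finite orbit.
\end{proof}

\end{document}
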